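\documentclass[reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{Tr}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathcal N}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\e}{\varepsilon}
\newcommand{\bu}{\mathbf u}
\newcommand{\sm}{\mathsf m}
\newcommand{\fd}{\mathfrak d}
\newcommand{\one}{\mathbf 1}
\newcommand{\av}[1]{\langle\!\langle #1\rangle\!\rangle}

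\title{The exact localization length of the one-dimensional block Anderson model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the one-dimensional block Anderson model with independent $W\times W$ GUE potentials and hopping $\lambda I$. Its bulk localization length is known to be $(W\lambda)^2$ up to factors $W^{\e}$. We find its exact asymptotics. Whenever $W\to\infty$ and $W\lambda^2\to\infty$, the $j$-th smallest nonnegative Lyapunov exponent is asymptotic to $(2j-1)/(8W\lambda^2\sin^2k)$, where $k$ is an explicit function of the energy. On the infinite lattice, every bulk eigenfunction decays at exactly the smallest of these rates. For small $\lambda$, the decay length is therefore $2(4-E^2)(W\lambda)^2$ lattice sites. On a long torus, for $W^{-1/2+\e}\le\lambda\le W^{C}$, we show that the mass profile of a typical bulk eigenvector converges to a normalized version of $\exp(\mathsf B(t)-|t|/2)$, where $\mathsf B$ is a two-sided Brownian motion. This gives a limit law for the radius of the region that carries half of the mass.
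\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A quantum particle in a disordered wire is localized, however weak the disorder. This instance of Anderson's phenomenon \cite{And} is well understood qualitatively, also for wires with many channels \cite{KS}. The quantitative theory is much less complete. Physics makes three predictions for a wire with $W\gg1$ channels and no time-reversal symmetry \cite{Dor,MPK,FM91,FM94}. The localization length is an explicit multiple of $W$ times the mean free path. The smallest Lyapunov exponents are in the ratios $1:3:5:\cdots$. The envelope of an eigenvector is random, with a universal law.

For random band matrices of band width $W$, the predicted scale $W^2$ has now been established. Yau and Yin \cite{YY} and Erd\H os and Riabov \cite{ER} proved delocalization below this scale, and Drogin \cite{Dro25} proved localization above it. Ghosal and Remy \cite{GR} constructed the limit law of eigenvalues and eigenvectors for a Gaussian band matrix whose size is comparable to $W^2$. In dimension two, Lai and Yang \cite{LY} obtained exponential lower bounds on the localization length.

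The block Anderson model, which goes back to Wegner \cite{Weg}, is closer to a Schr\"odinger operator, because its hopping $\lambda I$ is deterministic. It is localized on a single block when $\lambda\ll W^{-1/2}$ \cite{PSSS}. For $W^{-1/2+\e}\le\lambda\le W^{-\e}$ and polynomial volume, Truong, Yang and Yin \cite{TYY} proved that the localization length is at least $W^{-\e}(W\lambda)^2$, unless the system is shorter than that. They left the upper bound open. For $\lambda=1$ and GOE blocks, Drogin \cite{Dro26} proved that the gaps between Lyapunov exponents are at least $c/W$. Most recently, Yin \cite{Yin} proved matching upper and lower bounds on the localization length, up to factors $W^\e$, for all couplings and volumes.

In this paper, we remove the factors $W^\e$, identify the constant, and prove the three predictions above for the block Anderson model. To our knowledge, results of this precision were available only in other regimes or for special models. For a fixed number of channels and vanishing disorder, Lyapunov exponents have been computed perturbatively \cite{SB,RSB}. Grabsch \cite{Gra} recently derived the Lyapunov spectrum of a continuum model with matrix white noise. For a single weakly disordered channel, the Brownian shape of eigenvectors is due to Rifkind and Vir\'ag \cite{RV} and Dumaz and Labb\'e \cite{DL}; see also \cite{Duc}. In our setting, the disorder in one block need not be small, and the limit is driven by the number of channels.

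\subsection{The model}

\begin{definition}[Block Anderson model]
Let $W\ge1$ and $\lambda>0$. Let $V_x$ be independent $W\times W$ GUE matrices with entries of variance $W^{-1}$. For $\C^W$-valued $\psi$, set
\[
(H\psi)(x)=V_x\psi(x)+\lambda\psi(x-1)+\lambda\psi(x+1).
\]
The block index $x$ ranges over $\Z$ or over the torus $\Z_n$. We write $H_{[x,y]}$ for the Dirichlet restriction to the blocks $x,\dots,y$.
\end{definition}

On the torus, this is the model of \cite{TYY} with $d=1$, $A_0=0$, $A_1=I$ and $L=nW$ lattice sites. Following \cite{TYY}, the \emph{localization length} $\ell(\bu)$ of a unit vector $\bu$ is the least radius, in lattice sites, of an arc that carries half of its $\ell^2$-mass.

On $\Z$, the equation $H\psi=E\psi$ has the transfer matrices
\[
T_x=\begin{pmatrix}\lambda^{-1}(E-V_x)&-I\\ I&0\end{pmatrix}.
\]
Their Lyapunov exponents are $\pm\gamma_1,\dots,\pm\gamma_W$, which we order as $0\le\gamma_1(E)\le\dots\le\gamma_W(E)$.

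\subsection{Overview of the main results}
The relevant length, measured in blocks, is $\xi(E)=8W\lambda^2\sin^2k(E)$, where $k(E)$ is a renormalized quasi-momentum. We prove the following in the bulk of the spectrum.
\begin{itemize}
\item {\bf Lyapunov spectrum} (Theorem \ref{thm:lyap}). We have $\gamma_j\sim(2j-1)/\xi$ as soon as $W\to\infty$ and $W\lambda^2\to\infty$. No separation from the threshold by a power or a logarithm is needed, and $\lambda$ may grow arbitrarily fast.
\item {\bf Decay of eigenfunctions} (Corollary \ref{cor:decay}). On $\Z$, every eigenfunction decays at the exact rate $\gamma_1\sim1/\xi$.
\item {\bf Shape and localization length} (Theorem \ref{thm:shape}). On a long torus, the eigenvector profiles and the ratios $\ell(\bu)/(W\xi)$ have explicit limit laws that do not depend on $E$ or $\lambda$.
\end{itemize}

\subsection{New ideas}
We do not use the loop hierarchy of \cite{YY,TYY,Yin}, and we work at a real energy. We add the blocks one at a time, each by a matrix Brownian motion. The part of the wire that has not yet been added is replaced by its deterministic self-energy, which is absorbing. The flux that reaches this absorbing end from a fixed source is then almost an exponential martingale. Ward's identity gives its quadratic variation, and hence the constant in $\xi$. Moving the spectral parameter along a characteristic is a familiar device \cite{SW,YY}, and the flux is similar in spirit to the martingale of Sabot and Zeng \cite{SZ}.

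The argument needs one estimate: the normalized trace of the resolvent at the moving end stays within optimal distance of its deterministic value, for all times and from any initial condition (Theorem \ref{thm:stab}). Both this estimate and the control of the flux rest on the elementary inequality \eqref{eq:gain}, a strict form of the Schwarz--Pick lemma.

To pass from the flux to eigenvectors, we close a finite wire by a matrix Cauchy boundary condition, as in scattering theory \cite{Bro}. The Wigner--Smith formula \cite{Smi} then identifies eigenvectors with size-biased scattering states. A Gaussian duality shows that each linear statistic of such a state has the law of a flux. The size-biasing favors rare events, and we recover it by testing these laws against a truncation of $v\log v$.

\medskip\noindent{\bf Organization of the remaining text.}
Section \ref{sec:main} states the results, and Section \ref{sec:tools} introduces the flow and the flux. Sections \ref{sec:lyap} and \ref{sec:shape} deduce the results from Theorem \ref{thm:stab}, which is proved in Section \ref{sec:stab}. Appendix \ref{app} treats the deterministic parameters.

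Constants $c,C>0$ may depend on the fixed parameters $\kappa$ and $\fd$ below, but not on $W,\lambda,n,E$. We write $a\asymp b$ if $cb\le a\le Cb$. For a random variable, $\|\cdot\|_p$ is the $L^p$-norm. An event holds \emph{with high probability} if, for every fixed $D$, its complement has probability at most $W^{-D}$ for large $W$. We write $X\prec Y$ or $X=O_\prec(Y)$ if $|X|\le W^\e Y$ with high probability for every fixed $\e>0$. The projection onto block $x$ is $P_x$, and $G(x,y)$ denotes a block of the matrix $G$.

\section{Main results}\label{sec:main}

The limiting density of states is $\rho(E)=\pi^{-1}\im m(E+\ii0)$, where $m:\C_+\to\C_+$ solves
\begin{equation}\label{eq:dyson}
m(z)=\frac1{2\pi}\int_0^{2\pi}\frac{\dd p}{2\lambda\cos p-z-m(z)}.
\end{equation}
The set $\{\rho>0\}$ is an interval with the following parametrization; see Lemma \ref{lem:det}.

\begin{definition}
For $k\in(0,\pi)$, define $\alpha>0$ and $E$ by
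\begin{equation}\label{eq:k}
4\lambda^2(\sinh^2\alpha+\sin^2k)\tanh\alpha=1,\qquad E=-2\lambda\cos k\,\frac{\cosh2\alpha}{\cosh\alpha}.
\end{equation}
Let $k(E)$ be the inverse of $k\mapsto E$. Fix $\kappa\in(0,1)$. The \emph{bulk} is the set $\{E:\sin k(E)\ge\kappa\}$. We set
\[
\xi(E)=8W\lambda^2\sin^2k(E),\qquad \N=\frac{W\lambda^2}{1+\lambda^2}.
\]
\end{definition}

In the bulk, $\xi\sim2W\lambda^2(4-E^2)$ as $\lambda\to0$, and $\xi\sim2W(4\lambda^2-E^2)$ as $\lambda\to\infty$. The parameter $\N$ is the effective number of channels. It diverges exactly when both $W$ and $W\lambda^2$ do.

\begin{theorem}[Lyapunov spectrum]\label{thm:lyap}
There is $C=C(\kappa)$ such that, for all $W\ge1$, $\lambda>0$, $E$ in the bulk and $1\le j\le W$,
\begin{equation}\label{eq:lyap}
\Big|\frac{\xi(E)}{j^2}\sum_{i=1}^j\gamma_i(E)-1\Big|\le C\Big(\frac1{\sqrt{j\N}}+\frac j{\N}\Big).
\end{equation}
In particular, $\gamma_1=(1+O(\N^{-1/2}))/\xi$. If $\N\to\infty$ and $j=o(\N)$, then $\gamma_j=(1+o(1))(2j-1)/\xi$.
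\end{theorem}

\begin{corollary}[Decay of eigenfunctions]\label{cor:decay}
Suppose that $\N$ exceeds a constant depending on $\kappa$. Almost surely, $H$ on $\Z$ has pure point spectrum in the bulk, and every eigenfunction $\psi$ with eigenvalue $E$ in the bulk satisfies
\[
\lim_{x\to\pm\infty}\frac1{|x|}\log\big(\|\psi(x)\|+\|\psi(x+1)\|\big)=-\gamma_1(E)=-\frac{1+O(\N^{-1/2})}{\xi(E)}.
\]
\end{corollary}

Pure point spectrum is classical \cite{KS}. For general strips, the exact rate of decay is a delicate question \cite{GS}, but here it follows from spectral averaging over a GUE block.

We turn to the torus. Let $(E_i,\bu_i)$ be the normalized eigenpairs of $H$ on $\Z_n$. The rescaled profile of $\bu_i$, seen from block $x$, is the probability measure
\[
\sm_{i,x}=\sum_{-n/2<y\le n/2}\|\bu_i(x+y)\|^2\,\delta_{4y/\xi(E_i)}.
\]
Let $\mathsf B$ be a two-sided standard Brownian motion, and put
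\[
\sm_*(\dd t)=\frac{e^{\mathsf B(t)-|t|/2}\,\dd t}{\int_\R e^{\mathsf B(r)-|r|/2}\,\dd r},\qquad
\ell_*=\min\Big\{r:\max_t\sm_*([t-r,t+r])\ge\tfrac12\Big\}\in(0,\infty).
\]

\begin{theorem}[Shape and localization length]\label{thm:shape}
Fix $\fd\in(0,1/2)$ and $0<k_1<k_2<\pi$. Let $W\to\infty$ with
\begin{equation}\label{eq:range}
W^{-1/2+\fd}\le\lambda\le W^{1/\fd},\qquad n\ge W\lambda^2(\log W)^2.
\end{equation}
Let $I=\{E:k_1\le k(E)\le k_2\}$ and $\mathcal I=\{i:E_i\in I\}$. For every bounded weakly continuous function $\Phi$ of a probability measure on $\R$,
\begin{equation}\label{eq:shape}
\frac1{|\mathcal I|}\sum_{i\in\mathcal I}\sum_{x\in\Z_n}\|\bu_i(x)\|^2\,\Phi(\sm_{i,x})\longrightarrow\E\Phi(\sm_*)\quad\text{in probability.}
\end{equation}
Consequently, the empirical distribution of
\[
\frac{\ell(\bu_i)}{2(W\lambda)^2\sin^2k(E_i)},\qquad i\in\mathcal I,
\]
converges weakly, in probability, to the law of $\ell_*$.
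\end{theorem}

\begin{remark}
There is no upper bound on $n$ in \eqref{eq:range}. Theorem \ref{thm:shape} describes typical eigenvectors, so it does not contain the bounds of \cite{TYY,Yin} that hold for all eigenvectors at once. We have not proved it for shorter tori or in the whole range $\N\to\infty$ of Theorem \ref{thm:lyap}. We also do not treat general hopping matrices, the Wegner orbital model, or dimension two.
\end{remark}

\section{Main tools}\label{sec:tools}

Throughout, $E$ is in the bulk. Define
\[
\zeta=e^{-\alpha+\ii k},\quad m=\frac{\zeta}{\lambda(1-\zeta^2)},\quad\Sigma=\lambda\zeta,\quad\eta_\pm=\lambda e^{\pm\alpha}\sin k,\quad\phi(z)=-\frac{\lambda^2}{E+z}.
\]
The map $\phi$ preserves $\C_+$, and $\im\phi(z)=|\phi'(z)|\im z$.

\begin{lemma}\label{lem:det}
The map $k\mapsto E$ is an increasing bijection from $(0,\pi)$ to $\{\rho>0\}$, and $m=m(E+\ii0)$. We have
\begin{equation}\label{eq:fix}
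\phi(\Sigma+m)=\Sigma,\quad\phi'(\Sigma+m)=\zeta^2,\quad\im\Sigma=\eta_-,\quad\im(\Sigma+m)=\eta_+ .
\end{equation}
In the bulk,
\begin{equation}\label{eq:sizes}
|m|\asymp\im m\asymp\frac1{1+\lambda},\quad\eta_+\asymp1+\lambda,\quad\eta_-\asymp\frac{\lambda^2}{1+\lambda},\quad|\partial_Ek|+|\partial_E\alpha|\le\frac C{1+\lambda},
\end{equation}
and $\eta_-\im m\to1/2$ uniformly as $\lambda\to\infty$.
\end{lemma}

In particular, $W\eta_-\im m\asymp\N$. Let $s(z)=\int(v-z)^{-1}\mu(\dd v)$ for a probability measure $\mu$, and let $\eta=\im z>0$. Then
\begin{equation}\label{eq:basic}
\eta|s|^2\le\im s\le\eta^{-1},\qquad|s'|\le\eta^{-1}\im s,\qquad|s''|\le2\eta^{-2}\im s.
\end{equation}
The bound on $s'$ shows that $\log|s|$ and $\log\im s$ are $1$-Lipschitz for the hyperbolic metric $|\dd z|/\eta$. We call this Harnack's inequality; it holds for any finite positive $\mu$. Applying $\re w^2=|w|^2-2(\im w)^2$ to $w=(v-z)^{-1}$ and using Jensen's inequality gives
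\begin{equation}\label{eq:gain}
\re s'\le\eta^{-1}\im s-2(\im s)^2.
\end{equation}

\subsection{Flows}
Let $V_x(r)$, $0\le r\le1$, be independent Hermitian Brownian motions with $V_x(1)=V_x$. Thus $\dd V\,A\,\dd V=W^{-1}\tr A\,\dd r$.

\begin{definition}[Flow]
Let $D_0$ be a deterministic Hermitian $W\times W$ matrix. For integers $x\ge0$ and $r\in[0,1)$, set
\[
D_{x+r}=D_x+V_{x+1}(r),\qquad D_{x+1}=-E-\lambda^2D_{(x+1)-}^{-1},\qquad z_{x+r}=\Sigma+(1-r)m,
\]
where $x-$ denotes a left limit. Further, set
\[
\eta_t=\im z_t,\quad R_t=(D_t-z_t)^{-1},\quad s_t(z)=W^{-1}\tr(D_t-z)^{-1},\quad\beta_t=\eta_t\big(s_t(z_t)-m\big).
\]
\end{definition}

If $D_0=-E$, then $D_{x-}$ is the Schur complement of $H_{[1,x]}-E$ onto block $x$. We always have $|\beta_t|\le C$. In each unit time interval, $\eta_t$ decreases linearly from $\eta_+$ to $\eta_-$, so
\begin{equation}\label{eq:sigma}
\sigma^2:=\int_x^{x+1}\frac{\dd t}{2W\eta_t^2}=\frac1{2W\eta_+\eta_-}=\frac4\xi\le\frac C{\N}.
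\end{equation}
At integer times,
\begin{equation}\label{eq:jump}
s_x(z)=\lambda^{-2}\phi(z)+\phi'(z)\,s_{x-}(\phi(z)).
\end{equation}
Since $m=\zeta/\lambda+\zeta^2m$, this gives $\beta_x=e^{2\ii k}\beta_{x-}$. Between integer times, It\^o's formula for $\mathsf R=(D_t-z)^{-1}$ at fixed $z$ reads
\begin{equation}\label{eq:ito}
\dd\mathsf R=-\mathsf R\,\dd V\,\mathsf R+s_t(z)\,\mathsf R^2\,\dd t.
\end{equation}
Evaluate $s=s_t$ and its derivatives along a line $\omega_t=\omega-ta$ with $\nu_t=\im\omega_t>0$. Then
\begin{equation}\label{eq:sde}
\dd s=(s-a)s'\,\dd t+\dd M,\qquad\dd s'=\big(s'^2+(s-a)s''\big)\dd t+\dd M'.
\end{equation}
Here $\dd M=-W^{-1}\tr(\mathsf R^2\dd V)$ and $\dd M'=-2W^{-1}\tr(\mathsf R^3\dd V)$, so that
\begin{equation}\label{eq:qv}
\dd\langle M,\bar M\rangle\le\frac{\im s}{W^2\nu_t^3}\dd t,\qquad\dd\langle M',\bar M'\rangle\le\frac{4\im s}{W^2\nu_t^5}\dd t.
\end{equation}

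The next theorem is the key estimate of the paper.

\begin{theorem}[Stability of the flow]\label{thm:stab}
For every $p\ge2$, uniformly in $W\ge1$, $\lambda>0$, $D_0$ and $t\ge0$,
\[
\|\beta_t\|_p\le C_p\big(W^{-1}+e^{-ct/(1+\lambda^2)}\big).
\]
\end{theorem}

\subsection{The flux}
Take $D_0=-E$. We couple the flow to a $W\times j$ matrix $u_t$, which jumps at integer times by $u_x=-\lambda D_{x-}^{-1}u_{x-}$. We use two kinds of sources.
\begin{itemize}
\item[(S1)] The matrix $u_0$ is an isometry independent of the $V_x$, and $u_t$ is constant between integer times. We put $e(1)=u_0$ and $e(x)=0$ for $x>1$.
\item[(S2)] We have $j=1$, $u_0=0$ and $\dd u_t=(a/W)^{1/2}\dd B_t$. Here $B$ is an independent standard complex Brownian motion in $\C^W$, and $a=a_x\ge0$ is a deterministic constant on $[x-1,x)$. The increment $e(x)$ of $u$ on this interval is a complex Gaussian vector with covariance $a_xI/W$.
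\end{itemize}
In both cases, Gaussian elimination gives, for $z\notin\R$,
\begin{equation}\label{eq:elim}
\big[(H_{[1,N]}-E-zP_N)^{-1}e\big](N)=(D_{N-}-z)^{-1}u_{N-}.
\end{equation}
Define the \emph{flux} $Y_t$, and when $Y_t>0$ the scalar $f_t$, by
\[
Y_t=u_t^*(\im R_t)u_t=\eta_t\,u_t^*R_t^*R_tu_t,\qquad f_t=j^{-1}\eta_t\tr\big(Y_t^{-1}u_t^*R_t^2u_t\big).
\]
We omit the subscript $t$ when possible, and write $s$ for $s_t(z_t)$.

\begin{lemma}[Flux equation]\label{lem:flux}
We have $|f|\le1$, and $Y$ and $|f|$ are continuous at integer times. In case \textup{(S1)},
\begin{equation}\label{eq:logdet}
\dd\log\det Y=\dd X+\Big[j\im(\beta f)-\frac{j^2(1-\re f^2)}{4W}\Big]\frac{\dd t}{\eta^2},
\end{equation}
where $X$ is a martingale with $\dd\langle X\rangle\le j(W\eta^2)^{-1}\dd t$. In case \textup{(S2)},
\begin{equation}\label{eq:Y}
\dd Y=Y\,\dd X+Y\eta^{-2}\im(\beta f)\,\dd t+a\im s\,\dd t+\dd\tilde X,
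\end{equation}
where $X,\tilde X$ are orthogonal local martingales with
\[
\dd\langle X\rangle=\frac{1-\re f^2}{2W\eta^2}\dd t,\qquad\dd\langle\tilde X\rangle\le\frac{CaY}{W\eta}\dd t.
\]
Put $\Xi=\eta^{-2}(|\beta|+j/W)+aY^{-1}\big(\im s+(W\eta)^{-1}\big)$, omitting the last term in case \textup{(S1)}. In both cases,
\begin{equation}\label{eq:f}
\int_{t_0}^{t}\frac{|f|^2}{\eta^2}\dd r\le\frac{CW}{\N}\Big(1+\int_{t_0}^t\Xi\,\dd r+\mathcal M_t\Big),
\end{equation}
where $\mathcal M$ is a local martingale with $\mathcal M_{t_0}=0$ and $\dd\langle\mathcal M\rangle\le C\Xi\,\dd t$.
\end{lemma}

\begin{proof}
At an integer time,
\[
u_x^*(D_x-z)^{-1}u_x=u_{x-}^*\big[(D_{x-}-\phi(z))^{-1}-D_{x-}^{-1}\big]u_{x-}.
\]
Take the imaginary part and the derivative at $z=\Sigma+m$. By \eqref{eq:fix}, $Y_x=Y_{x-}$ and $f_x=e^{2\ii k}f_{x-}$.

Between integer times, \eqref{eq:ito} and its derivative in $z$ give
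\begin{align*}
\dd R&=-R\,\dd V\,R+\eta^{-1}\beta R^2\dd t,\\
\dd(\eta R^2)&=-\eta(R^2\dd V\,R+R\,\dd V\,R^2)+\big[(s'-\eta^{-1}\im m)\,\eta R^2+2\beta R^3\big]\dd t.
\end{align*}
Consider (S1). Both $f$ and $\dd\log\det Y$ are unchanged if $u$ is multiplied on the right by a fixed invertible matrix. We may therefore compute the differentials at a time when $Y=I$. Then $U=\eta^{1/2}Ru$ and $\tilde U=\eta^{1/2}R^*u$ are isometries, since $R$ is normal. The matrix $F=\eta u^*R^2u=\tilde U^*U$ has norm at most one, so $|f|\le1$. Moreover,
\[
\dd Y=-\eta^{-1}\im(\tilde U^*\dd V\,U)+\eta^{-2}\im(\beta F)\,\dd t,\qquad
\tr(\dd Y)^2=\frac{j^2-\re(\tr F)^2}{2W\eta^2}\dd t.
\]
Inserting this into $\dd\log\det Y=\tr\dd Y-\frac12\tr(\dd Y)^2$ proves \eqref{eq:logdet}.

Next,
\[
j\,\dd f=\tr\dd F-\tr(\dd Y\,F)+\tr(\dd Y\,\dd Y\,F)-\tr(\dd Y\,\dd F).
\]
The martingale parts of $\dd Y$ and $\dd F$ are sums of two terms $\eta^{-1}A^*\dd V A'$, where $A,A'$ are $W\times j$ matrices of norm at most one. Hence the last two terms are $O(j^2/(W\eta^2))\dd t$. Also $\|u^*R^3u\|\le\eta^{-2}$. Therefore
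\begin{equation}\label{eq:df}
\dd f=(s'-\eta^{-1}\im m)f\,\dd t+O(\Xi)\,\dd t+\dd\mathcal M^f,\qquad\dd\langle\mathcal M^f,\bar{\mathcal M}^f\rangle\le C\Xi\,\dd t.
\end{equation}

In case (S2), the motion of $u$ adds to $\dd(u^*Au)$ the drift $aW^{-1}\tr A\,\dd t$ and a martingale. This martingale is orthogonal to $V$ and has quadratic variation at most $CaW^{-1}(\|Au\|^2+\|A^*u\|^2)\dd t$. For $A=\im R$ and $A=\eta R^2$, we have $|W^{-1}\tr A|\le\im s$ and $\|Au\|^2=\|A^*u\|^2\le Y/\eta$. This gives \eqref{eq:Y}, and it gives \eqref{eq:df} with the larger $\Xi$.

By \eqref{eq:gain} and $\eta\im m\le C$, we have $\re s'-\eta^{-1}\im m\le-2(\im m)^2+C\eta^{-2}|\beta|$. Thus
\[
\dd|f|^2\le-4(\im m)^2|f|^2\dd t+C\Xi\,\dd t+2\re(\bar f\,\dd\mathcal M^f).
\]
Let $w(t)=\int_t^\infty e^{-4(\im m)^2(r-t)}\eta_r^{-2}\dd r$. Then $\dot w=4(\im m)^2w-\eta^{-2}$, and $w\le C/(\eta_+\eta_-(\im m)^2)\le CW/\N$. Integrating $\dd(w|f|^2)$ proves \eqref{eq:f}.
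\end{proof}

\subsection{Standard estimates}
Let $\mathcal H=\mathcal H_0+\operatorname{diag}(v_1,\dots,v_q)$, where $\mathcal H_0$ is Hermitian, the variables $\mathcal H_0,v_1,\dots,v_q$ are independent, and each $v_i$ has a density bounded by $\sqrt W$. All our operators have this form, with $v_i$ the diagonal entries of the GUE blocks. The Wegner and Minami estimates \cite{CGK} state that, for $t>0$ and any interval $J$,
\begin{equation}\label{eq:wegner}
\P\big(\|(\mathcal H-E)^{-1}\|\ge t\big)\le Cq\sqrt W/t,\qquad
\P(\mathcal H\text{ has two eigenvalues in }J)\le C(q\sqrt W|J|)^2.
\end{equation}
Let $\mu_i$ be the spectral measure of the $i$-th coordinate vector, and let $\mathcal A(E)$ be events that do not depend on $v_i$. Spectral averaging \cite{SiW}, which also holds in infinite volume, states that
\begin{equation}\label{eq:avg}
\E\int\one_{\mathcal A(E)}\,\mu_i(\dd E)\le\sqrt W\int\P(\mathcal A(E))\,\dd E.
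\end{equation}

\section{Lyapunov exponents}\label{sec:lyap}

\begin{proof}[\bf Proof of Theorem \ref{thm:lyap}]
Use the source (S1) with a Haar distributed isometry $u_0$. We first show that
\begin{equation}\label{eq:ident}
\lim_{x\to\infty}x^{-1}\E\log\det Y_x=-2(\gamma_1+\dots+\gamma_j).
\end{equation}
Let $\Pi_x$ be the matrix solution of $H\Pi=E\Pi$ with $\Pi_0=0$ and $\Pi_1=I$. Let $K_x$ be the $(x,1)$ block of $(H_{[1,x]}-E-\Sigma P_x)^{-1}$. Then $K_x^*=-(\lambda\Pi_{x+1}+\bar\Sigma\Pi_x)^{-1}$. Since $\Pi_x^*\Pi_{x+1}$ is Hermitian,
\[
\|(\lambda\Pi_{x+1}+\bar\Sigma\Pi_x)v\|^2=\|(\lambda\Pi_{x+1}+\re\Sigma\,\Pi_x)v\|^2+\eta_-^2\|\Pi_xv\|^2.
\]
So the singular values of $K_x^{-1}$ are comparable, uniformly in $x$, to those of $T_x\cdots T_1$ restricted to $\C^W\oplus0$.

The subspace $T_1(\C^W\oplus0)$ is the graph of $\lambda^{-1}(E-V_1)$. It is almost surely transversal to any given $W$-dimensional subspace. Indeed, transversality fails on the zero set of a polynomial in $V_1$ that is nonzero on complex matrices, and hence on Hermitian ones. As $V_1$ is independent of $T_2,T_3,\dots$, Oseledets' theorem shows that the singular values of $K_x$ decay at the rates $\gamma_1,\dots,\gamma_W$.

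By \eqref{eq:elim}, $Y_x=\eta_-u_0^*K_x^*K_xu_0$. The ratio $\det Y_x/(\eta_-^j\|\wedge^jK_x\|^2)$ is at most one. It is at least the squared overlap of $\wedge^ju_0$ with the top right singular $j$-vector of $K_x$. This overlap is almost surely nonzero, and its law does not depend on $x$. Hence $x^{-1}\log\det Y_x$ converges in probability to the right side of \eqref{eq:ident}. It is bounded in $L^2$ by \eqref{eq:logdet}, so \eqref{eq:ident} follows.

For a nonnegative process $h$, put
\[
\av h=\limsup_{x\to\infty}\frac{\eta_+\eta_-}x\int_0^x\frac{\E h_t}{\eta_t^2}\,\dd t .
\]
Then $\av1=1$, and Theorem \ref{thm:stab} gives $\av{|\beta|^2}\le CW^{-2}$. Taking expectations in \eqref{eq:f} gives $\av{|f|^2}\le Cj/\N$. Now take expectations in \eqref{eq:logdet}, and use \eqref{eq:ident} and $4W\eta_+\eta_-=\xi/2$. We obtain
\[
\Big|\frac\xi{j^2}\sum_{i\le j}\gamma_i-1\Big|\le\frac{4W}j\av{|\beta||f|}+\av{|f|^2}\le\frac C{\sqrt{j\N}}+\frac{Cj}{\N},
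\]
which is \eqref{eq:lyap}.

Let $S_j=\gamma_1+\dots+\gamma_j$. For bounded $j$, the asymptotics of $\gamma_j=S_j-S_{j-1}$ follow directly. For $1\ll j\ll\N$, use $S_j-S_{j-r}\le r\gamma_j\le S_{j+r}-S_j$ with $r=\lfloor\e j\rfloor$, and then let $\e\to0$.
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{cor:decay}]
Fix $E$ in the bulk. By Theorem \ref{thm:lyap}, $\gamma_1>0$. By Oseledets' theorem and the transversality argument above, the following hold almost surely.
\begin{itemize}
\item A solution on $\{x\ge0\}$ decays exponentially if $\psi(1)=K_+\psi(0)$, and grows exponentially otherwise. Here $K_+$ is a Hermitian matrix depending only on $V_1,V_2,\dots$.
\item The rate of decay is exactly $\gamma_1$, unless $\psi(0)$ lies in a proper subspace $S_+$ that depends on the same variables.
\end{itemize}
Define $K_-$ and $S_-$ on the left in the same way. A nonzero polynomially bounded solution on $\Z$ then has $0\ne\psi(0)\in\ker A$, where $A=V_0-E+\lambda(K_++K_-)$.

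Separate one coordinate of block $0$, and write $A=\big(\begin{smallmatrix}*&b^*\\b&A'\end{smallmatrix}\big)$. Almost surely, $A'$ is invertible, so $\psi(0)$ is proportional to $(1,-A'^{-1}b)$. Given $A'$ and $(V_x)_{x\ne0}$, the vector $b$ has a density. Hence $(1,-A'^{-1}b)\notin S_+\cup S_-$ almost surely.

Call $E$ good if all these almost sure statements hold. Goodness does not depend on the diagonal entry of $V_0$ at the chosen coordinate. By \eqref{eq:avg}, the spectral measure of that coordinate is almost surely carried, in the bulk, by good energies. At a good energy, every nonzero polynomially bounded solution decays at the exact rate $\gamma_1$ on both sides.

Apply this to each of the $2W$ coordinates of blocks $0$ and $1$, which together form a cyclic set. Spectrally almost every energy has a polynomially bounded solution, by Sch'nol's theorem, and is therefore an eigenvalue. Each eigenvalue is an atom of one of these $2W$ spectral measures, and is therefore good.
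\end{proof}

\section{Shape of the eigenvectors}\label{sec:shape}

In this section, we assume \eqref{eq:range}, so $\N\ge W^{2\fd}/2$. We choose $\kappa$ so that $I$ lies in the bulk. Exponents in bounds of the form $W^C$ depend only on $\fd$, and $W$ is always large. We put
\[
\mathsf X_x=\mathsf B(\sigma^2x)-\sigma^2x/2,
\]
where $\mathsf B$ is a standard Brownian motion and $\sigma^2=4/\xi(E)$.

\subsection{Brownian approximation of the flux}

\begin{proposition}\label{prop:bm}
Fix $K>0$. Let $W\lambda^2\le x_0\le N\le KW\lambda^2\log W$. Use the source \textup{(S2)} with $a_x=0$ for $x<x_0$, with $a_{x_0}\ge W^{-K}$, and with all $a_x\le W^K$. Then $Y_N$ can be coupled with $\mathsf X$ so that
\[
Y_N=\big(1+O_\prec(\N^{-1/2})\big)\im m\sum_{x=x_0}^Na_x\,e^{\mathsf X_N-\mathsf X_x}.
\]
\end{proposition}

\begin{proof}
Since $\N\gg\log W$, Theorem \ref{thm:stab} gives $\beta_t\prec W^{-1}$ for $t\in[x_0-1,N]$. This holds simultaneously for all such $t$, by a polynomial net and the H\"older continuity of $V_x(r)$. In particular, $\im s=(1+O_\prec(\N^{-1}))\im m$. The vector $u_{x_0-}=e(x_0)$ is Gaussian and independent of $R_{x_0-}$, and $\tr(\im R)^2\le W\im s/\eta$. Concentration of Gaussian quadratic forms gives
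\[
Y_{x_0}=(1+O_\prec(\N^{-1/2}))\,a_{x_0}\im m.
\]

From now on, integrals and martingales start at time $x_0$. Note that $\int^N(W\eta^2)^{-1}\dd t=O(\log W)$. Define
\[
\mathcal E_t=\exp\Big(X_t-\tfrac12\langle X\rangle_t+\int^t\eta^{-2}\im(\beta f)\,\dd r\Big),\qquad Z_t=\frac{Y_t}{\mathcal E_t},\qquad A_t=Y_{x_0}+\int^t\frac{a\im s}{\mathcal E}\,\dd r.
\]
Then $\sup_t|\log\mathcal E_t|\prec1$, and so $\log(A_N/A_{x_0})\prec1$. By \eqref{eq:Y}, $Z-A$ is a local martingale. Stop it when $Z>2A$ or $\im s<\frac12\im m$. Until then,
\[
\dd\langle Z-A\rangle\le\frac{CZ\,\dd A}{W\eta\im s}\le\frac C{\N}A\,\dd A .
\]
Hence $\mathcal Z=\int A^{-1}\dd(Z-A)$ has quadratic variation $O_\prec(\N^{-1})$. Integration by parts gives $|Z_t-A_t|\le2A_t\sup|\mathcal Z|$. Thus, with high probability, the stopping does not occur, and
\begin{equation}\label{eq:ZA}
Z_t=(1+O_\prec(\N^{-1/2}))A_t\qquad\text{for all }t\in[x_0,N].
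\end{equation}

It follows that $\int aY^{-1}\im s\,\dd t=\int Z^{-1}\dd A\prec1$. Therefore $\int\Xi\,\dd t\prec1$, and \eqref{eq:f} gives $\int|f|^2(W\eta^2)^{-1}\dd t\prec\N^{-1}$. By \eqref{eq:sigma} and the Cauchy--Schwarz inequality,
\[
\langle X\rangle_t=\sigma^2(t-x_0)+O_\prec(\N^{-1}),\qquad\int\eta^{-2}|\beta f|\,\dd t\prec\N^{-1/2}.
\]
By the Dambis--Dubins--Schwarz theorem, $X$ is a Brownian motion run with the clock $\langle X\rangle$. The Brownian modulus of continuity then gives
\[
\log\mathcal E_t=\mathsf X_x-\mathsf X_{x_0}+O_\prec(\N^{-1/2})\qquad\text{for }|t-x|\le1.
\]
Inserting this and \eqref{eq:ZA} into $Y_N=\mathcal E_NZ_N$ completes the proof.
\end{proof}

\subsection{Eigenvectors of a window}
Let $b=\lceil KW\lambda^2\log W\rceil$, where the constant $K$ is chosen later. Then $b=o(n)$. Partition $I$ into intervals $J$ of length between $W^{-1}$ and $2W^{-1}$. Let $\Sigma_J$ be the value of $\Sigma$ at the center of $J$. Take a Haar unitary $U$ independent of $H$, and define the Hermitian matrix $C_J$ and the window operator $H^J$ by
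\[
U=(C_J-\bar\Sigma_J)(C_J-\Sigma_J)^{-1},\qquad H^J=H_{[-3b,3b]}-C_JP_{3b}.
\]
Let $\iota$ embed $\C^W$ as block $3b$, and let $v$ be an independent complex Gaussian vector with covariance $I/W$. For $E\in J$, define the scattering state
\[
\psi=\mathcal R\iota v,\qquad\mathcal R=(H_{[-3b,3b]}-E-\Sigma_JP_{3b})^{-1}.
\]
The inverse exists for all real $E$. Indeed, a null vector must vanish on block $3b$, and then it vanishes everywhere.

\begin{lemma}\label{lem:KR}
Let $\Psi\ge0$ be a measurable function of an energy and a unit vector modulo phase. Summing over the normalized eigenpairs $(E',\varphi)$ of $H^J$, we have
\[
\E\sum_{E'\in J}\Psi(E',\varphi)=\frac W\pi\int_J\E\big[\im\Sigma_J\,\|\psi\|^2\,\Psi(E,\psi/\|\psi\|)\big]\dd E .
\]
\end{lemma}

\begin{proof}
Let $\eta=\im\Sigma_J$ and $S(E)=I+2\ii\eta\,\iota^*\mathcal R\iota$. The identity $\mathcal R-\mathcal R^*=2\ii\eta\,\mathcal R^*\iota\iota^*\mathcal R$ shows that $S$ is unitary and that $S^*\partial_ES=2\ii\eta\,\iota^*\mathcal R^*\mathcal R\iota$.

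A vector is an eigenvector of $H^J$ at $E$ exactly when it equals $\mathcal R\iota w$ with $\iota^*\mathcal R\iota w=(C_J-\Sigma_J)^{-1}w$. This condition says that $U^*S(E)w=w$. An eigenphase of $U^*S(E)$ with unit eigenvector $w$ increases with $E$ at speed $2\eta\|\mathcal R\iota w\|^2$. Replace $U$ by $e^{\ii\vartheta}U$ with $\vartheta$ uniform, which does not change its law, and change variables from $\vartheta$ to $E$ along each eigenphase. The left side of the lemma becomes
\[
\frac1{2\pi}\int_J\E\sum_w2\eta\|\mathcal R\iota w\|^2\,\Psi\big(E,\mathcal R\iota w/\|\mathcal R\iota w\|\big)\dd E ,
\]
where $w$ runs over the $W$ unit eigenvectors of $U^*S(E)$. Given $H$, this matrix is Haar distributed, so a randomly chosen $w$ is uniform on the sphere. By homogeneity, we may replace it by $v$.
\end{proof}

Put $p_y=\im\Sigma_J\|\psi(y)\|^2/\im m$. Let $\sm_\psi$ be the probability measure proportional to $\sum_{|y|\le b}p_y\delta_{\sigma^2y}$. Define $\sm_\varphi$ in the same way for an eigenvector $\varphi$ of $H^J$, with $\sigma^2$ taken at its eigenvalue.

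\begin{proposition}\label{prop:window}
Let $\Phi$ be continuous with values in $[0,1]$. Uniformly in $J$ and $E\in J$,
\[
\E[p_0\Phi(\sm_\psi)]\ge\E\Phi(\sm_*)-o(1).
\]
\end{proposition}

\begin{proof}
We argue along an arbitrary sequence of parameters.

\emph{Step 1: Duality.} Let $a_y\ge0$ be weights on $[-b,b]$. The matrices $a^{1/2}\mathcal R\iota$ and $\iota^*\mathcal R^*a^{1/2}$ have the same nonzero singular values. Hence $\sum_ya_y\|\psi(y)\|^2$ has the same law as $\|\iota^*\mathcal R^*e\|^2$, where $e$ is the source (S2). Start the flow at block $-3b$, and let $N$ be the time at which block $3b$ is completed. By \eqref{eq:elim},
\[
\im\Sigma_J\|\iota^*\mathcal R^*e\|^2=\im\big[u_{N-}^*(D_{N-}-\Sigma_J)^{-1}u_{N-}\big].
\]
By \eqref{eq:sizes} and Harnack's inequality, this equals $(1+O(W^{-1}))Y_N$.

Put $p_y^*=e^{\mathsf X_{3b}-\mathsf X_y}$. Suppose that the weights are polynomially bounded and that the first nonzero one is at least polynomially large. Then Proposition \ref{prop:bm} gives a coupling, depending on the weights, such that
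\begin{equation}\label{eq:couple}
\sum_ya_yp_y=\big(1+O(W^{-\fd/2})\big)\sum_ya_yp_y^*\quad\text{with high probability.}
\end{equation}

\emph{Step 2: Truncation.} We have $\E p_y^*=1$ and $\E(p_0^*)^2=e^{3\sigma^2b}\le W^{K_1}$, where $K_1$ depends on $K$. Set $M_1=W^{K_1+1}$ and $M=WM_1$. Applying \eqref{eq:couple} to $p_0$ alone gives
\begin{equation}\label{eq:trunc}
\E[p_0;\,p_0\le M_1]=1+o(1),\qquad\E[p_0;\,M_1<p_0\le WM]=o(1).
\end{equation}
Let $g$ be bounded and continuous on $\R$ with $\inf g>0$. Put $A=\sigma^2\sum_{|y|\le b}g(\sigma^2y)p_y$, and define $A^*$ likewise from $p^*_y$. Then $\E A^*=O(\log W)$. By \eqref{eq:couple} and Markov's inequality,
\begin{equation}\label{eq:trunc2}
M_1\,\P(A\ge M/2)=o(1).
\end{equation}

\emph{Step 3: Size-biasing.} Let $h(r)=\int_0^r\min\{\log(r'/M),0\}\,\dd r'$. Then $|h|\le M$ and $h''(r)=r^{-1}\one_{r<M}$. For $|\e|\le1/2$,
\[
|h((1+\e)r)-h(r)|\le C|\e|(1+r\log M).
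\]
Hence \eqref{eq:couple} gives $\E h(A+\tau p_0)=\E h(A^*+\tau p_0^*)+o(1)$, uniformly for $\tau$ in compact subsets of $(0,\infty)$. Integrate this against $\chi''(\tau)$, where $\chi\in C_c^\infty(0,\infty)$, and integrate by parts twice. This yields
\[
\int\chi(\tau)\,\E\Big[\frac{p_0^2}{A+\tau p_0};\,A+\tau p_0<M\Big]\dd\tau
=\int\chi(\tau)\,\E\Big[\frac{(p_0^*)^2}{A^*+\tau p_0^*};\,A^*+\tau p_0^*<M\Big]\dd\tau+o(1).
\]
The fraction on the left is at most $p_0/\tau$. By \eqref{eq:trunc} and \eqref{eq:trunc2}, we may replace its truncation by $p_0\le M_1$. On the right, we may remove the truncation for the same reasons, since $\E[p_0^*;\,p_0^*>M_1]\le W^{-1}$. Let $\mathbb Q$ be the probability measure proportional to $p_0\one_{p_0\le M_1}\dd\P$, and let $\dd\mathbb Q^*=p_0^*\,\dd\P$. We have shown that
\begin{equation}\label{eq:stieltjes}
\E_{\mathbb Q}\int\frac{\chi(\tau)\,\dd\tau}{A/p_0+\tau}=\E_{\mathbb Q^*}\int\frac{\chi(\tau)\,\dd\tau}{A^*/p_0^*+\tau}+o(1).
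\end{equation}

\emph{Step 4: The limit.} Under $\mathbb Q^*$, the drift of $\mathsf X$ on $[0,3b]$ changes sign. So $p_y^*/p_0^*=e^{\mathsf X_0-\mathsf X_y}$ is distributed as the process $e^{\mathsf B(t)-|t|/2}$ sampled at $t=\sigma^2y$. Since $\sigma^2\to0$ and $\sigma^2b\to\infty$, the ratio $A^*/p_0^*$ converges in law to $\int g(t)e^{\mathsf B(t)-|t|/2}\dd t$. Stieltjes transforms determine laws on $[0,\infty)$, so by \eqref{eq:stieltjes}, $A/p_0$ has the same limit under $\mathbb Q$.

Considering $g+\e$, and using the tightness given by $g=1$, extends this to all bounded continuous $g\ge0$. This is the standard criterion \cite[Chapter 4]{Kal} for the finite random measures $\sigma^2\sum_y(p_y/p_0)\delta_{\sigma^2y}$ to converge in law, in the weak topology, to $e^{\mathsf B(t)-|t|/2}\dd t$. Thus $\E_{\mathbb Q}\Phi(\sm_\psi)\to\E\Phi(\sm_*)$, and \eqref{eq:trunc} completes the proof.
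\end{proof}

\subsection{From the window to the torus}
We need a rough localization estimate, which we prove by the fractional moment method \cite{AM}.

\begin{lemma}\label{lem:loc}
For every $D>0$, the following holds if $K$ is large enough. For the eigenpairs $(E_i,\bu_i)$ of $H$ on $\Z_n$, and also for those of any $H^J$,
\[
\E\sum_{E_i\in I}\|\bu_i(0)\|^2\,\one\Big\{\sum_{|y|\ge b}\|\bu_i(y)\|^2>W^{-D}\Big\}\le W^{-D}.
\]
\end{lemma}

\begin{proof}
Fix $E\in I$. Put $G_x=(H_{[1,x]}-E)^{-1}$ and $g_x=\E\|G_x(x,1)\|^{1/4}$. Let $N=\lceil K_0W\lambda^2\log W\rceil$ and $y=\lceil N/2\rceil$, and let $\mathcal R_N=(H_{[1,N]}-E-\Sigma P_N)^{-1}$. In what follows, $c$ and $C$ do not depend on $K_0$.

Apply Proposition \ref{prop:bm} with the single source $a_y=1$, for which $Y_N=\eta_-\|\mathcal R_N(N,y)e(y)\|^2$. The variable $\mathsf X_N-\mathsf X_y$ is Gaussian with mean $-\tau/2$ and variance $\tau\ge cK_0\log W$. Also, given $H$, we have $W\|\mathcal R_N(N,y)e(y)\|^2\ge\|\mathcal R_N(N,y)\|^2$ with probability at least $1/e$. Therefore
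\[
\P\big(\|\mathcal R_N(N,y)\|\ge W^{C-cK_0}\big)\le W^{-cK_0}.
\]
The resolvent identity gives
\[
G_N(N,1)=-\lambda\big(I-\Sigma G_N(N,N)\big)\mathcal R_N(N,y)\,G_{y-1}(y-1,1).
\]
Bound the two other resolvents by \eqref{eq:wegner}. On the exceptional event, use the Cauchy--Schwarz inequality and the bound $\E\|G_x\|^{1/2}\le W^C$ for $x\le N+1$, which also follows from \eqref{eq:wegner}. We get $g_N\le W^{C-cK_0}$.

Next,
\[
G_{x+x'+1}(x+x'+1,1)=\lambda^2\,(H_{[x+2,x+x'+1]}-E)^{-1}(x+x'+1,x+2)\;G_{x+x'+1}(x+1,x+1)\;G_x(x,1).
\]
The outer factors are independent and do not involve $V_{x+1}$. The middle one is the inverse of $V_{x+1}$ plus a matrix that does not involve $V_{x+1}$. Averaging over $V_{x+1}$ by \eqref{eq:wegner} gives $g_{x+x'+1}\le W^Cg_xg_{x'}$. For a large fixed $K_0$, iteration yields
\[
g_x\le W^{C-x/(N+1)}\qquad\text{for all }x\ge1.
\]

Let $G^\circ$ be the resolvent at $E$ of the operator in the lemma with block $0$ removed. Each nonzero block $G^\circ(y,\pm1)$ with $|y|\ge b$ equals $-\lambda G^\circ(y,y)$ times the corner block of a Dirichlet resolvent on the blocks between $0$ and $y$. That resolvent involves neither $V_y$ nor $C_J$. Averaging over $V_y$, we find that $\Gamma(E)=\lambda\sum_{|y|\ge b}\sum_\pm\|G^\circ(y,\pm1)\|$ satisfies
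\[
\E\,\Gamma(E)^{1/4}\le W^C\sum_{x\ge b-1}g_x\le W^{C-K/(2K_0)}.
\]
Set $\Gamma(E)=\infty$ if $G^\circ$ does not exist. An eigenvector with eigenvalue $E$ satisfies $\bu(y)=-\lambda\sum_\pm G^\circ(y,\pm1)\bu(0)$, so its mass on $\{|y|\ge b\}$ is at most $\Gamma(E)^2$. The event $\{\Gamma(E)^2>W^{-D}\}$ does not depend on $V_0$. The lemma now follows from \eqref{eq:avg}, applied to the $W$ coordinates of block $0$, and Markov's inequality.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm:shape}]
It suffices to treat $\Phi$ with values in $[0,1]$ that is Lipschitz for the bounded-Lipschitz metric. Fix $D$ large in terms of $\fd$, and take $K$ from Lemma \ref{lem:loc}. Let $J^-$ consist of the points of $J$ at distance at least $W^{-2}$ from its endpoints. Define
\[
F_x=\sum_{i\in\mathcal I}\|\bu_i(x)\|^2\Phi(\sm_{i,x})\le W,\qquad
\Theta_0=\sum_J\sum_{E'\in J^-}\|\varphi(0)\|^2\Phi(\sm_\varphi)\le W^C,
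\]
where $(E',\varphi)$ runs over the eigenpairs of $H^J$. Let $\varrho=\int_I\rho(E)\,\dd E$, which is bounded below by \eqref{eq:sizes}. Lemma \ref{lem:KR} and Proposition \ref{prop:window} give
\begin{equation}\label{eq:lower}
W^{-1}\E\Theta_0\ge\varrho\,\E\Phi(\sm_*)-o(1).
\end{equation}

We claim that $\E(\Theta_0-F_0)_+=o(1)$. Call $\bu_i$ bad if $i\in\mathcal I$ and its mass outside $(-2b,2b)$ exceeds $W^{-D}$. By Lemma \ref{lem:loc}, translation invariance and \eqref{eq:wegner}, the following hold outside an event of probability $W^{C-D/4}$.
\begin{itemize}
\item[(i)] The bad vectors have total mass at most $1/4$ on $[-b,b]$.
\item[(ii)] Each eigenvalue of $H^J$ in $J$ is at distance at least $W^{-D/4}$ from the other eigenvalues of $H^J$.
\end{itemize}
By Lemma \ref{lem:loc}, we may also discard those $\varphi$ whose mass outside $(-b,b)$ exceeds $W^{-D}$.

For a remaining $\varphi$, let $\varphi^\circ=\one_{[-b,b]}\varphi$. Then $\|(H-E')\varphi^\circ\|\le\frac12W^{-D/3}$. So the eigenvectors of $H$ with $|E_i-E'|>W^{-D/3}$ carry at most $1/4$ of the spectral measure of $\varphi^\circ$. By (i), the bad ones carry at most $1/4$. Hence some $\bu_i$ is not bad and has $|E_i-E'|\le W^{-D/3}$. It satisfies $\|(H^J-E')\one_{[-2b,2b]}\bu_i\|\le2W^{-D/3}$. By (ii), $\|\bu_i-\varphi\|\le CW^{-D/12}$ for a suitable phase of $\varphi$.

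The map $\varphi\mapsto\bu_i$ is injective. For a fixed $J$, this follows from orthogonality, and for different $J$, from $E_i\in J$. Matched terms of $\Theta_0$ and $F_0$ differ by $O(W^{-D/12})$, and there are at most $W^C$ of them. This proves the claim.

Define $\Theta_x$ by translation, using independent copies of $U$. The variables $\min\{\Theta_x/W,1\}$ are bounded and have range of dependence $6b=o(n)$, so they obey the weak law of large numbers. Together with \eqref{eq:lower}, the claim and $F_x\le W$, this gives
\[
\frac1{nW}\sum_xF_x\ge\varrho\,\E\Phi(\sm_*)-o(1)\quad\text{with probability }1-o(1).
\]
The same bound holds for $1-\Phi$. The two left sides add up to $|\mathcal I|/(nW)$. This is $\varrho+o(1)$ in probability, by the global law for the density of states; see \cite[Section 1.1]{Yin} for a statement that is uniform in $\lambda$. So both lower bounds are asymptotically equalities, which proves \eqref{eq:shape}.

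Finally, the half-mass radius of a probability measure is weakly continuous at every measure with a positive continuous density, and thus almost surely at $\sm_*$. Since $W\xi/4=2(W\lambda)^2\sin^2k$ and $1\ll\xi\ll n$, the last assertion follows from \eqref{eq:shape}.
\end{proof}

\section{Stability of the flow}\label{sec:stab}

This section proves Theorem \ref{thm:stab}. By Lemma \ref{lem:det}, we can fix $\lambda_0=\lambda_0(\kappa)\ge1$ such that $\eta_t\im m\ge1/4$ for all $\lambda\ge\lambda_0$.

\subsection{Step 1: Large coupling}
Let $\lambda\ge\lambda_0$. By \eqref{eq:sde} and \eqref{eq:qv},
\[
\dd\beta=(s'-\eta^{-1}\im m)\beta\,\dd t+\eta\,\dd M,\qquad\eta^2\dd\langle M,\bar M\rangle\le(W\eta)^{-2}\dd t.
\]
Maximizing the right side of \eqref{eq:gain} over $\im s$ gives $\re s'\le1/(8\eta^2)$. Hence $\re s'-\eta^{-1}\im m\le-1/(8\eta^2)$. Since $|\beta|$ is continuous at integer times, It\^o's formula and Young's inequality give
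\[
\frac{\dd}{\dd t}\E|\beta|^p\le-\frac p{16\eta^2}\E|\beta|^p+\frac{C_p}{\eta^2W^p}.
\]
As $\eta\asymp\lambda$, the theorem follows in this case.

From now on, $\lambda\le\lambda_0$, so that $\im m\asymp\eta_+\asymp1$.

\subsection{Step 2: Attraction from any initial condition}
Let $s$ be the Stieltjes transform of a probability measure. Let $\hat s_t$ be the Stieltjes transform of its free convolution with the semicircle law of variance $t$. We recall from \cite{Bia} that
\[
\partial_t\hat s_t=\hat s_t\hat s_t',\qquad\hat s_t(z)=s(z+t\hat s_t(z)),\qquad|\hat s_1|\le1,
\]
and that $\hat s_t(\omega-ts(\omega))=s(\omega)$ whenever $\omega-ts(\omega)\in\C_+$. In analogy with \eqref{eq:jump}, define
\[
\mathcal Ts=\lambda^{-2}\phi+\phi'\cdot(\hat s_1\circ\phi).
\]
This is again the Stieltjes transform of a probability measure. We use the norm $\|s\|_B=\sup_{z\in\C_+}|s(z)|\im z$. The map \eqref{eq:jump} preserves distances in this norm.

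\begin{lemma}\label{lem:bloch}
For any two such transforms $s,\tilde s$ and any integer $x\ge1$,
\[
\|\mathcal Ts-\mathcal T\tilde s\|_B\le\|s-\tilde s\|_B,\qquad\|\mathcal T^{2x}s-\mathcal T^{2x}\tilde s\|_B^4\le2(\lambda^2+2)/x.
\]
\end{lemma}

\begin{proof}
In this proof, $s$ and $\tilde s$ denote the two deterministic evolutions. Fix a terminal point in $\C_+$. Follow it backward in time along $\dot z=-\frac12(s+\tilde s)$, applying $\phi$ at integer times. The height $\eta=\im z$ increases backward within each unit interval, so the curve exists.

Let $\mathsf b=\eta(s-\tilde s)$ along the curve. Then $|\mathsf b|$ is continuous at integer times, and in between
\[
\dot{\mathsf b}=\tfrac12\big(s'+\tilde s'-\eta^{-1}\im(s+\tilde s)\big)\mathsf b .
\]
By \eqref{eq:basic}, $|\mathsf b|^2\le2\eta\im(s+\tilde s)$. Together with \eqref{eq:gain}, this gives
\[
\frac{\dd}{\dd t}|\mathsf b|\le-\big((\im s)^2+(\im\tilde s)^2\big)|\mathsf b|\le-\frac{|\mathsf b|^5}{8\eta^2}.
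\]
So $|\mathsf b|$ is nonincreasing, which proves the first bound. Moreover, $|\mathsf b|^{-4}$ increases at rate at least $1/(2\eta^2)$.

By \eqref{eq:basic}, $\eta^2$ changes by at most $2$ within a unit interval. If $\eta>\lambda$ at the end of an interval, then $\eta>\lambda$ at its start. Since $\im\phi(z)\le\lambda^2/\im z$, we then have $\eta<\lambda$ at the end of the previous interval. Hence $\eta^2\le\lambda^2+2$ throughout at least one of any two consecutive intervals. This proves the second bound.
\end{proof}

\begin{lemma}\label{lem:noise}
For all $\e>0$ and $p\ge2$, uniformly in $D_0$, we have $\P(\|s_1-\mathcal Ts_0\|_B>\e)\le C_{p,\e}W^{-p}$.
\end{lemma}

\begin{proof}
Let $\hat s_1$ be the free convolution of $s_0$ at time $1$. We must bound $\|s_{1-}-\hat s_1\|_B$. Fix a small $h>0$.

If $\im z\ge h$, apply \eqref{eq:sde} along the line $z+(1-t)\hat s_1(z)$, with $a=\hat s_1(z)$. There $s-a$ vanishes at time $0$, and $|s'|\le h^{-2}$. The Burkholder--Davis--Gundy and Gronwall inequalities give $\|s_{1-}(z)-\hat s_1(z)\|_p\le C_{p,h}/W$.

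Let $d(z)$ be the distance from $z$ to the spectrum of $D_0$. The set $\{\im z\ge h,\ d(z)\le1/h\}$ has an $h^4$-net with at most $C_hW$ points. Both functions are $h^{-2}$-Lipschitz on $\{\im z\ge h\}$. So, outside an event of probability $C_{p,h}W^{-p}$, we have $|s_{1-}-\hat s_1|\im z\le Ch$ on this set, and also $\|V_1\|\le3$.

If $d(z)>1/h$, then both functions are within $C/d(z)^2$ of $s_0(z)$. As $\im z\le d(z)$, the same bound holds. Finally, suppose $\im z\le h$. Then $|\hat s_1|\im z\le h$, and Harnack's inequality gives $|s_{1-}(z)|\im z\le h|s_{1-}(\re z+\ii h)|\le Ch$. Taking $h$ small in terms of $\e$ completes the proof.
\end{proof}

Let $\tilde s(z)=(-E-\Sigma-z)^{-1}$, the Stieltjes transform of a Cauchy law. Then $\tilde s(z_0)=m$, and by \eqref{eq:fix} the map $\mathcal T$ preserves this property. By the first bound of Lemma \ref{lem:bloch},
\[
|\beta_x|\le\|s_x-\mathcal T^x\tilde s\|_B\le\|\mathcal T^xs_0-\mathcal T^x\tilde s\|_B+\sum_{y<x}\|s_{y+1}-\mathcal Ts_y\|_B .
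\]
Now use the second bound of Lemma \ref{lem:bloch}, Lemma \ref{lem:noise}, and the Markov property of $(D_x)$. For every $\e>0$, we obtain an integer $x_\e$ such that
\begin{equation}\label{eq:attract}
\P(|\beta_x|>\e)\le C_{p,\e}W^{-p}\qquad\text{for all }x\ge x_\e .
\end{equation}

\subsection{Step 3: Sharp estimate in one block}

\begin{lemma}\label{lem:block}
There are constants $\e,\vartheta\in(0,1)$ such that, if $|\beta_0|\le\e$, then
\[
\|\beta_1\|_p\le\vartheta|\beta_0|+C_p/W,\qquad\|\beta_t\|_p\le C|\beta_0|+C_p/W\quad\text{for }0\le t\le1.
\]
\end{lemma}

\begin{proof}
Throughout, $t=1$ refers to the left limit.

\emph{The deterministic part.} Let $\theta=\eta_-/\eta_+=1-\im m/\eta_+$. By \eqref{eq:gain},
\[
\re s_0'(z_0)\le1-\theta-2(\im m)^2+C\e .
\]
Since $|s_0''|\le C$ near $z_0$, there is a constant $c_0\in(0,1)$ with the following property. If $\e$ is small, then on the disc $\mathbb D=\{|\omega-z_0|\le c_0\}$,
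\[
\im\omega\ge c_0,\qquad\im s_0\ge c_0,\qquad\re(1-ts_0')\ge1-t+t(\theta+c_0)\ge c_0\quad\text{for }0\le t\le1.
\]
So $\omega\mapsto\omega-ts_0(\omega)$ multiplies distances in $\mathbb D$ by at least $1-t+t(\theta+c_0)$. It sends $z_0$ to $z_t-t\beta_0/\eta_+$. For small $\e$, it therefore sends some $\omega^t$ with $|\omega^t-z_0|\le c_0/2$ to $z_t$. Since $t(s_0(\omega^t)-m)=\omega^t-z_0$, we get
\[
\eta_t|s_0(\omega^t)-m|\le\frac{\eta_t}{\eta_+}\cdot\frac{|\beta_0|}{1-t+t(\theta+c_0)}.
\]
This is at most $|\beta_0|/c_0$. At $t=1$, it is at most $\theta|\beta_0|/(\theta+c_0)\le|\beta_0|/(1+c_0)$. It remains to prove that
\begin{equation}\label{eq:local}
\|s_t(z_t)-s_0(\omega^t)\|_p\le C_p/(W\eta_t).
\end{equation}

\emph{Small deviations.} Let $\omega\in\mathbb D$, $a=s_0(\omega)$, $\omega_r=\omega-ra$ and $\nu_r=\im\omega_r$, and suppose that $\nu_t>0$. Put $\e_1=c_0/4$. We claim that
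\begin{equation}\label{eq:tail}
\P(|s_t(\omega_t)-a|\ge v)\le C_p(W\nu_tv)^{-p}\qquad\text{for }0<v\le\e_1.
\end{equation}
The function $q_r=s_0'(\omega)/(1-rs_0'(\omega))$ is bounded and solves $\dot q=q^2$. Let $P_r=s_r(\omega_r)-a$ and $Q_r=s_r'(\omega_r)-q_r$. By \eqref{eq:sde},
\[
\dd P=(q+Q)P\,\dd r+\dd M,\qquad\dd Q=\big((2q+Q)Q+Ps''\big)\dd r+\dd M',\qquad P_0=Q_0=0.
\]
Let $\tau$ be the first time at which $|P|+\nu|Q|\ge\e_1$. Before $\tau$, we have $\im s\le C$ and $|s''|\le C\nu^{-2}$. Let $\mathsf P(r)$ and $\mathsf Q(r)$ be the $L^p$-norms of the suprema of $|P|$ and $|Q|$ over $[0,r\wedge\tau]$. Since $\dot\nu\le-c_0$, \eqref{eq:qv} and the Burkholder--Davis--Gundy inequality give
\begin{align*}
\mathsf P(r)&\le\int_0^r\Big(C+\frac{\e_1}\nu\Big)\mathsf P\,\dd r'+\frac{C_p}{W\nu_r},\\
\mathsf Q(r)&\le\int_0^r\Big(C+\frac{\e_1}\nu\Big)\mathsf Q\,\dd r'+C\int_0^r\frac{\mathsf P}{\nu^2}\,\dd r'+\frac{C_p}{W\nu_r^2}.
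\end{align*}
The Gronwall factor from $r'$ to $r$ is at most $C(\nu_{r'}/\nu_r)^{1/4}$. Hence $\mathsf P(r)\le C_p/(W\nu_r)$ and $\mathsf Q(r)\le C_p/(W\nu_r^2)$.

By Markov's inequality, the probability that $\tau\le t$ and $2^i\nu_t\le\nu_\tau<2^{i+1}\nu_t$ is at most $C_p(2^iW\nu_t)^{-p}$. Summing over $i\ge0$ gives $\P(\tau\le t)\le C_p(W\nu_t)^{-p}$. Together with the bound on $\mathsf P(t)$, this proves \eqref{eq:tail}.

\emph{Large deviations.} Let $\Delta=|s_t(z_t)-s_0(\omega^t)|$. For $0<h\le c_0/2$, the line that starts at $\omega^t+\ii h$ ends at a point $z^h$ with $\im z^h\ge\eta_t+c_0h$ and $|z^h-z_t|\le Ch$. Harnack's inequality gives $|s_t(z_t)|\le C(1+h/\eta_t)|s_t(z^h)|$. Applying \eqref{eq:tail} to this line with $v=\e_1$, we get
\[
\P\big(\Delta\ge C(1+h/\eta_t)\big)\le C_p(Wh)^{-p}.
\]
Also, $\Delta\le C/\eta_t$ always. Combining these two bounds with \eqref{eq:tail} for $\omega=\omega^t$ shows that $\P(\Delta\ge v)\le C_p(W\eta_tv)^{-p}$ for all $v>0$. Since $p$ is arbitrary, \eqref{eq:local} follows.
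\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm:stab}]
By Step 1, we may assume that $\lambda\le\lambda_0$. Take $\e$ and $\vartheta$ from Lemma \ref{lem:block}. For $x\ge x_\e$, apply that lemma conditionally on $D_x$ when $|\beta_x|\le\e$. Otherwise, use \eqref{eq:attract} and $|\beta|\le C$. This gives
\[
\|\beta_{x+1}\|_p\le\vartheta\|\beta_x\|_p+C_p/W,\qquad\|\beta_t\|_p\le C\|\beta_x\|_p+C_p/W\quad\text{for }x\le t\le x+1.
\]
Iterating the first inequality and then applying the second completes the proof.
\end{proof}

\appendix
\section{Proof of Lemma \ref{lem:det}}\label{app}

Every $\omega\in\C_+$ can be written uniquely as $\omega=-\lambda(\zeta+\zeta^{-1})$ with $\zeta=e^{-\alpha+\ii k}$, $\alpha>0$ and $k\in(0,\pi)$. For $z+m=\omega$, the integral in \eqref{eq:dyson} equals
\[
\frac\zeta{\lambda(1-\zeta^2)}=\frac{\sinh\alpha\cos k+\ii\cosh\alpha\sin k}{2\lambda(\sinh^2\alpha+\sin^2k)}.
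\]
By \cite{Bia}, the energies with $\rho>0$ are exactly the real values of $\omega-m$ obtained in this way, and the corresponding $m$ is the boundary value $m(E+\ii0)$. We have $\im\omega=2\lambda\sinh\alpha\sin k$, so $\omega-m$ is real exactly when the first equation in \eqref{eq:k} holds. Its left side increases in $\alpha$ from $0$ to $\infty$, so $\alpha$ is unique. Taking the real part of $\omega-m$ gives the second equation in \eqref{eq:k}. We also obtain
\[
|m|^2=\tanh\alpha,\qquad\im m=2\lambda\sinh\alpha\sin k=\eta_+-\eta_-,\qquad-E-m-\Sigma=\lambda/\zeta .
\]
These identities give \eqref{eq:fix}.

Differentiating the first equation in \eqref{eq:k} yields
\[
\Big(\sinh2\alpha+\frac{2(\sinh^2\alpha+\sin^2k)}{\sinh2\alpha}\Big)\frac{\dd\alpha}{\dd k}=-\sin2k .
\]
So $\dd\alpha/\dd k$ has the sign of $-\cos k$, and $|\dd\alpha/\dd k|\le1/\sin k$. As $\cosh2\alpha/\cosh\alpha$ is increasing in $\alpha$, we get
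\[
\frac{\dd E}{\dd k}\ge2\lambda\sin k\,\frac{\cosh2\alpha}{\cosh\alpha}>0 .
\]
In the bulk, \eqref{eq:k} gives $\sinh\alpha\asymp\lambda^{-1}$ for $\lambda\le1$ and $\sinh\alpha\asymp\lambda^{-2}$ for $\lambda\ge1$. This proves \eqref{eq:sizes}. Finally, $4\lambda^2\alpha\sin^2k\to1$ as $\lambda\to\infty$, so $\eta_-\im m=\lambda^2(1-e^{-2\alpha})\sin^2k\to1/2$. \qed

\end{document}
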